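\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\J}{\mathcal J}
\newcommand{\B}{\mathcal B}
\newcommand{\p}{\mathsf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[Submodular games on arbitrary networks]{Locality and convergence of equilibria in submodular games on arbitrary networks}
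\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the convergence problem for stochastic dynamic games with symmetric submodular interactions on a weighted network. The network may be dense or sparse, common noise is allowed, and no monotonicity, convexity or smallness is assumed. For Lipschitz interactions on any network, the minimal potential is attained, up to $O(R^{-1/2})$ per player, by a rule under which each player watches at most $2^R$ players. It follows that, along any locally convergent sequence of networks and for all but countably many values of a linear subsidy, the equilibria minimizing the potential converge to a strong equilibrium of a limit game. For controlled diffusions these are the only open-loop Nash equilibria. The same theorem yields the Bethe formula for the free energy of the ferromagnetic Potts model, and of the Ising model with fields of both signs, on locally tree-like graphs.\\[0.5em]
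\textbf{AMS(2020) subject classification}: 91A16, 91A43, 93E20, 82B20.
\end{abstract}

\maketitle

\section{Introduction}

Mean field games (MFGs in short), introduced in \cite{HMC,LL}, are meant to describe the Nash equilibria of games with many players. Two things make this description hard to justify. The limit game often has several equilibria, and one has to decide whether the equilibria of the finite games converge, and to which one. Moreover, in many applications a player reacts to a few neighbours and not to the whole population.

Dianetti, Ferrari, Fischer and Nendel \cite{DFFN} showed that a single condition, submodularity, produces strong equilibria in MFGs of very different kinds, without any uniqueness. Their analysis concerns the limit game. We show that, for symmetric pairwise interactions, the same condition also governs the passage to the limit, and that it does so on every network. Such games have a potential, whose minimizers are Nash equilibria. Our results can be summarized as follows.
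\begin{enumerate}
\item \emph{Locality.} On any network, the potential is nearly minimized by a rule under which each player observes boundedly many others, found by a short branching random walk. For most values of a subsidy parameter $h$, every minimizer is close to this rule. The errors do not depend on the size, the degrees or the geometry of the network (Theorem \ref{thm.local}).
\item \emph{Convergence and selection.} Along any locally convergent sequence of networks the minimal potential converges. For all but countably many $h$, the minimizers converge to a strong equilibrium of the limit game, which is determined by the local limit (Theorem \ref{thm.conv}). Complete graphs, graphons and Benjamini--Schramm limits are covered at once.
\item \emph{Free energies.} The free energy of a ferromagnetic spin system is the minimal potential of a game of this type. This leads to a proof of the Bethe formula on locally tree-like graphs (Theorem \ref{thm.bethe}).
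\end{enumerate}
The convergence statement fails if submodularity or symmetry is dropped, and the exceptional values of $h$ cannot be avoided (Remark \ref{rem.sharp}).

The difficulty is that a minimizer may use distant noises and global features of the network. On an expander one cannot remove this dependence by cutting the network into small pieces. We let each player compute the conditional law of her optimal trajectory given a local observation, and follow its $u$-quantile, with the same $u$ for everybody. If two neighbours had the same information, submodularity would guarantee that this costs nothing. A martingale argument provides a scale at which pooling their information changes almost nothing.

\subsection{Convergence and selection results in large games}
On the complete graph, convergence is well understood under monotonicity conditions \cite{CDLL}. Without them, limit points are weak equilibria \cite{Fi,La}, and selection principles were obtained for special models in \cite{CDFP,DFT,CD}. The theory of \cite{DFFN} was extended to forward-backward systems in \cite{Di} and to master equations in \cite{MZ}. The closest work on selection is by Daudin, Jackson and Seeger \cite{DJS}. They prove, with a rate, that open-loop equilibria of submodular potential MFGs select the minimizer of the potential for generic initial laws. Their potentials need not be pairwise, but the network is the complete graph.

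Dense networks lead to graphon games \cite{CH}, and distributed controls for convex problems with weak pairwise influence are studied in \cite{JL}. On sparse networks, the results we know of concern linear-quadratic games on transitive graphs \cite{LS}, or rely on contraction or convexity \cite{NT1,NT2}. We are not aware of an earlier convergence theorem on general sparse networks in a regime where the limit game has several equilibria.

Several ingredients are classical. Lemma \ref{lem.quantile} is a form of Lorentz's rearrangement inequality \cite{Lor}, and rounding at a common quantile underlies the Lov\'asz extension \cite{Lov,Ba}. The choice of a good scale is an energy increment argument, similar to conditioning in \cite{RT}. The lattice arguments go back to Topkis \cite{To}, and the link between differentiability in an external field and uniqueness to \cite{LML}.

\subsection{Examples}

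\subsubsection{Submodular games with regular controls}
For drift-controlled diffusions with idiosyncratic noise, the finite game has exactly one open-loop Nash equilibrium. Our theorems thus describe all its equilibria, for any horizon and any interaction strength.

\subsubsection{Submodular games with singular controls and optimal stopping}
Here the finite games may have many equilibria, and our results concern those that minimize the potential.

\subsubsection{Ferromagnetic spin systems}
The Bethe formula predicts the free energy of a spin system on graphs that converge locally to a tree. Dembo and Montanari \cite{DM} proved it for the Ising ferromagnet with a field of one sign. Dembo, Montanari and Sun \cite{DMS} formulated it on general limiting trees and proved it for the ferromagnetic Potts model in part of the parameter range. For Potts models on regular graphs, see \cite{DMSS,BBC}. Ruozzi \cite{Ru} showed, by sorting configurations on graph covers, that the Bethe approximation is a lower bound for log-supermodular models. We obtain the matching upper bound for two-spin ferromagnets with fields of arbitrary sign, and deduce the formula for the Potts model at all temperatures and nonnegative fields. To our knowledge, this was open on irregular trees, including the local limit of sparse Erd\H{o}s--R\'enyi graphs.

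\subsection{Outline of the paper}
Section \ref{sec.general} contains the abstract model and the two main theorems. Section \ref{sec.regular} treats regular controls, Section \ref{sec.singular} singular controls and stopping, and Section \ref{sec.spin} spin systems.

\section*{General notation}
Fix $T>0$ and a Borel probability $\pi$ on $[0,T]$. The set of \emph{trajectories} is $\X:=L^1(\pi;[0,1])$, with the $L^1$-norm $\|\cdot\|$ and the $\pi$-a.e.\ order. It is a Polish space and a lattice, and its monotone sequences converge in norm. A function $\Phi$ on a lattice is \emph{submodular} if $\Phi(x\vee y)+\Phi(x\wedge y)\le\Phi(x)+\Phi(y)$, the value $+\infty$ being allowed. We write $d_{\rm TV}(\mu,\nu):=\sup_A|\mu(A)-\nu(A)|$, and $H(\cdot\,|\,\cdot)$ denotes relative entropy.

\section{A general approach to submodular games on networks}\label{sec.general}

\subsection{Formulation of the abstract model}
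Let $\Omega^0$ and $\Omega^1$ be filtered probability spaces, carrying the common noise and the noise of one player. For a finite set $A$, we endow $\Omega_A:=\Omega^0\times(\Omega^1)^A$ with the product measure and the product filtration, augmented by the null sets. A measurable map $X\colon\Omega_A\to\X$ is \emph{adapted} if, for every $t$, $X\one_{[0,t]}$ is measurable with respect to the $\sigma$-field at time $t$.

Let $\Theta$ be a countable set of types. A \emph{network} $G=(V,\theta,P)$ consists of a finite set $V$ of players, types $\theta_i\in\Theta$, and weights satisfying
\[
P_{ij}=P_{ji}\ge0,\qquad P_{ii}=0,\qquad \sum_{j}P_{ij}\le1 .
\]
Set $\mathcal Y:=\Theta\times\Omega^1\times\X$. For a constant $K$, we are given a measurable private cost and a measurable interaction cost,
\[
c\colon\Omega^0\times\mathcal Y\to[0,\infty],\qquad f\colon\Omega^0\times\mathcal Y^2\to[0,K].
\]
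We omit the argument $\omega^0$. Dynamics and constraints are encoded by letting $c=\infty$ on trajectories that are not feasible. For a subsidy $h\in\R$ and $y=(\theta,\omega,x)$, put $c_h(y):=c(y)-h\|x\|$.

A \emph{profile} is a family $X=(X^i)_{i\in V}$ of adapted maps on $\Omega_V$. Thus every player may use all the noises. With $Y^i:=(\theta_i,\omega^i,X^i)$, player $i$ minimizes
\[
J_i(X):=\E\Big[c_h(Y^i)+\sum_jP_{ij}f(Y^i,Y^j)\Big].
\]
A profile is a \emph{Nash equilibrium} if no player can lower her cost by changing her own component.

\begin{assumption}\label{ass.reg}\
\begin{enumerate}
\item The cost $c$ is lower semicontinuous in the trajectory. For each $\theta$ there is an adapted $\bar X^\theta$ on $\Omega^0\times\Omega^1$ with $\E[c(\theta,\omega,\bar X^\theta)]\le K$.
\item We have $f(y,y')=f(y',y)$. There is a continuous, concave, increasing $\varpi$ with $\varpi(0)=0$ such that replacing a trajectory $x$ by $\tilde x$ changes $f$ by at most $\varpi(\|x-\tilde x\|)$.
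\end{enumerate}
\end{assumption}

The \emph{potential} and the \emph{value} are
\[
\J_G(X):=\frac1{|V|}\sum_i\E\Big[c_h(Y^i)+\frac12\sum_jP_{ij}f(Y^i,Y^j)\Big],\qquad v_G(h):=\inf_X\J_G(X).
\]
Minimizers are called \emph{optimal profiles}. As an infimum of affine functions, $v_G$ is concave, with slopes in $[-1,0]$. For $\delta>0$, let
\[
D_G(h,\delta):=\frac{2v_G(h)-v_G(h+\delta)-v_G(h-\delta)}{\delta}=\frac1\delta\int(\delta-|s-h|)^+\,(-v_G'')(ds).
\]
Since the measure $-v_G''$ has mass at most one,
\begin{equation}\label{eq.D}
D_G\ge0\qquad\text{and}\qquad\int_\R D_G(h,\delta)\,dh\le\delta .
\end{equation}

\subsection{Submodularity conditions and properties of optimal profiles}
Assumption \ref{ass.reg} and the following condition are in force throughout this section.

\begin{assumption}[Submodularity]\label{ass.sub}
For fixed types and noises, $c$ is submodular on $\X$ and $f$ is submodular on $\X^2$.
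\end{assumption}

\begin{lemma}\label{lem.opt}\
\begin{enumerate}
\item[a)] Optimal profiles exist and are Nash equilibria.
\item[b)] If $X$ is optimal, $\tilde X$ is any profile and $\delta>0$, then
\[
\frac1{|V|}\sum_i\E\|X^i-\tilde X^i\|\le D_G(h,\delta)+\frac{\J_G(\tilde X)-v_G(h)}{\delta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) The functional $\J_G$ is submodular. So, if two profiles are optimal up to $a$ and $a'$, their maximum is optimal up to $a+a'$. By Fatou's lemma, $\J_G$ is lower semicontinuous along monotone sequences. Let $X_m$ be optimal up to $2^{-m}$. Then $\sup_{m\ge n}X_m$ is optimal up to $2^{1-n}$, and the decreasing limit of these profiles is optimal. By the symmetry of $P$ and $f$, a change of $X^i$ modifies $J_i$ and $|V|\J_G$ by the same amount, which gives the Nash property.

b) Write $\Psi(X):=|V|^{-1}\sum_i\E\|X^i\|$. Then
\[
v_G(h+\delta)\le\J_G(X\vee\tilde X)-\delta\Psi(X\vee\tilde X),\qquad
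v_G(h-\delta)\le\J_G(X\wedge\tilde X)+\delta\Psi(X\wedge\tilde X).
\]
Add the two inequalities, and use submodularity and $\|x\vee y\|-\|x\wedge y\|=\|x-y\|$.
\end{proof}

\subsection{Quantiles of measures on the lattice of trajectories}
For $x\in\X$, let $\chi(x)(t,z):=\one_{\{x_t>z\}}$, $z\in[0,1]$. This defines an isometry of $\X$ into $L^1(\pi\otimes dz)$. For a probability $\rho$ on $\X$ and $u\in(0,1)$, the survival function and the quantile trajectory of $\rho$ are
\[
S_\rho:=\int\chi(x)\,\rho(dx),\qquad q^u(\rho)_t:=\int_0^1\one_{\{S_\rho(t,z)>u\}}\,dz .
\]
The element $q^u(\rho)\in\X$ is a Borel function of $(u,S_\rho)$, as one sees by approximating the indicator with $1\wedge n(S_\rho-u)^+$. Its restriction to $[0,t]$ depends only on the restriction of $S_\rho$ to $[0,t]\times[0,1]$.

\begin{lemma}\label{lem.quantile}\
\begin{enumerate}
\item[a)] $\int_0^1\|q^u(\rho)-q^u(\rho')\|\,du=\|S_\rho-S_{\rho'}\|_{L^1}$.
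\item[b)] Let $\Phi\colon\X^k\to[0,\infty]$ be lower semicontinuous and submodular, and let $\rho$ be a probability on $\X^k$ with marginals $\rho^1,\dots,\rho^k$. Then
\[
\int_0^1\Phi\big(q^u(\rho^1),\dots,q^u(\rho^k)\big)\,du\le\int\Phi\,d\rho .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) Survival functions are nonincreasing in $z$, so their superlevel sets in $z$ are nested intervals. Hence
\[
|q^u(\rho)_t-q^u(\rho')_t|=\int_0^1\big|\one_{\{S_\rho(t,z)>u\}}-\one_{\{S_{\rho'}(t,z)>u\}}\big|\,dz ,
\]
and it remains to integrate in $u$ and $t$.

b) Let $x^1,x^2,\dots\in\X^k$ be independent with law $\rho$, and let $\rho_m$ be the empirical measure of the first $m$ of them. There is a fixed finite sequence of operations $(a,b)\mapsto(a\vee b,a\wedge b)$ that sorts every list of $m$ real numbers, for instance bubble sort. Applied to $x^1,\dots,x^m$, it produces their pointwise order statistics $x^{(1)}\ge\dots\ge x^{(m)}$, and no operation increases the sum of the values of $\Phi$. For $u\in(\frac{j-1}m,\frac jm)$ we have $(q^u(\rho_m^1),\dots,q^u(\rho^k_m))=x^{(j)}$. So the claim holds for $\rho_m$.

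By the law of large numbers, we can fix a realization for which $\int\Phi\,d\rho_m\to\int\Phi\,d\rho$ and $S_{\rho^l_m}\to S_{\rho^l}$ in $L^1$ for all $l$. By a), along a subsequence, $q^u(\rho_m^l)\to q^u(\rho^l)$ for a.e.\ $u$. Lower semicontinuity and Fatou's lemma conclude the proof.
\end{proof}

\subsection{Local rules and the limit game}
Let $\bar P$ be the symmetric stochastic matrix obtained by adding $1-\sum_jP_{ij}$ to the $i$-th diagonal entry of $P$. An \emph{$r$-sample from $i$} is a random list of $2^r$ players, defined recursively. The $0$-sample is $(i)$. To get an $(r+1)$-sample, draw $j$ from $\bar P(i,\cdot)$ and concatenate independent $r$-samples from $i$ and from $j$. Samples are always independent of the noises.

The first half of an $(r+1)$-sample is an $r$-sample. Hence there are \emph{infinite samples}, whose first $2^r$ entries form an $r$-sample for every $r$. Three further properties follow by induction:
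\begin{itemize}
\item each entry of an $r$-sample is reached from $i$ in at most $r$ steps of $\bar P$;
\item if $i$ is uniformly distributed, so is each entry;
\item replacing each entry by an independent $s$-sample from it gives an $(r+s)$-sample.
\end{itemize}

The \emph{pattern} $\p$ of a list of players records the types of its entries and the partition of its positions into blocks occupied by the same player. The \emph{observation} of the list consists of $\p$, the common noise, and the noise of the player occupying each block. The names of the players are not observed. Given $\p$, the observed noises have the product law, whatever the network. We denote by $\Pi_r(G)$ the law of the pattern of an $r$-sample from a uniform player.

\begin{definition}
A sequence of networks $(G_n)$ \emph{converges locally} if, for every $r$, $\Pi_r(G_n)$ converges in total variation to some $\Pi_r$.
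\end{definition}

\begin{example}\label{ex.networks}\
\begin{enumerate}
\item[a)] With one type, stochastic matrices $P^n$ with $\max_{ij}P^n_{ij}\to0$ converge locally, since all entries of a sample are distinct with probability tending to one. This is the mean field case.
\item[b)] Let $A_n$ be the adjacency matrices of graphs with types and with degrees at most $\Delta$. Suppose they converge in the sense of Benjamini and Schramm \cite{BS}, that is, the ball of any fixed radius around a uniform vertex converges in law. Then the networks with weights $A_n/\Delta$ converge locally.
\item[c)] If graphs on $n$ vertices converge to a graphon, the networks with weights $A_n/n$ converge locally. Indeed, up to $o(1)$, the probability of a pattern is a linear combination of homomorphism densities of trees.
\item[d)] If $\Theta$ is finite, every sequence of networks has a locally convergent subsequence.
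\end{enumerate}
\end{example}

Draw a pair $(I,I')$ with law $\bar P_{ij}/|V|$ and, given this pair, independent infinite samples from $I$ and $I'$. We write $\E_G$ for the expectation over these draws and the noises. Let $O_r$ and $O'_r$ be the observations of the first $2^r$ entries of the two samples, and let $\hat O_r$ be the observation of the concatenation of these two lists. It determines $O_r$, $O'_r$ and the event $\{I\ne I'\}$. Since $\bar P$ is symmetric,
\begin{equation}\label{eq.swap}
\text{the concatenation, in either order, is an $(r+1)$-sample from a uniform player.}
\end{equation}
We abbreviate $f^\circ:=\one_{\{I\ne I'\}}f$, so that $\J_G(X)=\E_G[c_h(Y^I)+\frac12f^\circ(Y^I,Y^{I'})]$.

\begin{definition}
A \emph{local rule of order $r$} assigns to each pattern $\p$ of length $2^r$ an adapted map $\phi(\p,\cdot)$ from the observed noises to $\X$. We require that $\sup_\p\bar c_\phi(\p)<\infty$, where $\bar c_\phi(\p)$ is the expected private cost $c$ of the first entry when she follows $\phi(\p,\cdot)$.
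\end{definition}

We write $\phi(O):=\phi(O_r)$ and $Y_\phi:=(\theta_I,\omega^I,\phi(O))$, define $\phi(O')$ and $Y'_\phi$ likewise, and set
\[
\J_G(\phi):=\E_G\big[c_h(Y_\phi)+\tfrac12f^\circ(Y_\phi,Y'_\phi)\big].
\]
This is the integral, with respect to $\Pi_{r+1}(G)$, of a bounded function that does not depend on $G$.

\begin{lemma}\label{lem.rule}
For every local rule $\phi$, every optimal profile $X$ and every $\delta>0$,
\[
\J_G(\phi)\ge v_G(h),\qquad \E_G\|X^I-\phi(O)\|\le D_G(h,\delta)+\frac{\J_G(\phi)-v_G(h)}\delta .
\]
\end{lemma}

\begin{proof}
Let the players draw independent $r$-samples, each from herself, and apply $\phi$. Every outcome of the draws defines a profile, and the average potential of these profiles is $\J_G(\phi)$. This gives the first claim. The second follows by averaging Lemma \ref{lem.opt}\,b).
\end{proof}

Now let $(G_n)$ converge locally. By \eqref{eq.swap}, the laws of the patterns in $\hat O_r$ converge, and their limits are consistent in $r$. Kolmogorov's theorem gives a random pattern on two copies of $\N$. We attach independent noises to its blocks and add a common noise. The resulting expectation is denoted by $\E_\infty$. The observations, $f^\circ$ and $\J_\infty(\phi)$ are defined on this space as before. Expectations of bounded functions of $\hat O_r$ converge, and $\J_{G_n}(\phi)\to\J_\infty(\phi)$ for every local rule.

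\begin{definition}\label{def.limit}
A pair $(X_*,X'_*)$ is a \emph{strong equilibrium of the limit game} if it is the $L^1$-limit of $(\phi_m(O),\phi_m(O'))$ for some local rules $\phi_m$ and if, for every local rule $\beta$,
\begin{equation}\label{eq.nash}
\E_\infty\big[c_h(Y_*)+f^\circ(Y_*,Y'_*)\big]\le\E_\infty\big[c_h(Y_\beta)+f^\circ(Y_\beta,Y'_*)\big].
\end{equation}
Here $Y_*:=(\theta_I,\omega^I,X_*)$ and $Y'_*:=(\theta_{I'},\omega^{I'},X'_*)$.
\end{definition}

Remark \ref{rem.meaning} relates this notion to the usual ones.

\subsection{Locality and convergence of equilibria}
Our first main result holds on every single network.

\begin{theorem}\label{thm.local}
Let $R\ge1$ be an integer and $\eps_R:=\varpi\big(\frac1{2\sqrt R}\big)$. For all networks $G,G'$ and all $h\in\R$, the following hold.
\begin{enumerate}
\item[a)] There is a local rule $\phi$ of order less than $R$ with $\bar c_\phi\le2K+|h|$ and
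\[
\J_G(\phi)\le v_G(h)+\eps_R .
\]
\item[b)] $|v_G(h)-v_{G'}(h)|\le\eps_R+(3K+2|h|)\,d_{\rm TV}\big(\Pi_R(G),\Pi_R(G')\big)$.
\item[c)] With $\phi$ as in a), every optimal profile $X$ satisfies
\[
\E_G\|X^I-\phi(O)\|\le\sqrt{\eps_R}+D_G(h,\sqrt{\eps_R}),
\]
and the integral of the last term over $h\in\R$ is at most $\sqrt{\eps_R}$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) Fix an optimal profile $X$. We proceed in four steps.

\smallskip\noindent\emph{Step 1: the quantile rules.}
Let $\rho_r=\rho_r(O_r)$ be the conditional law of $X^I$ given $O_r$. For a pattern $\p$ of positive probability it is obtained as follows. For each list $(i_1,\dots,i_{2^r})$ with pattern $\p$, freeze the common noise and the noises of the listed players at the observed values, and take the law of $X^{i_1}$ under the remaining noises. Then average over the lists with their conditional probabilities given $\p$. These weights are the correct ones because the observed noises have the same law for all lists with pattern $\p$.

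Since $X$ is adapted, Fubini's theorem shows that, for fixed $\p$, the restriction of $S_{\rho_r}$ to $[0,t]\times[0,1]$ is measurable at time $t$. Therefore
\[
\phi^u_r:=q^u(\rho_r)
\]
is adapted for each $\p$ and $u$. On patterns of probability zero we use $\bar X^\theta$, applied to the first entry. Note that $\rho'_r:=\rho_r(O_r')$ is the conditional law of $X^{I'}$ given $O_r'$.

\smallskip\noindent\emph{Step 2: choice of the scale.}
The process $S_{\rho_r}=\E_G[\chi(X^I)\,|\,O_r]$, $r\ge0$, is a martingale of $[0,1]$-valued functions in $L^2(\pi\otimes dz)$. Hence
\[
\sum_{r=0}^{R-1}\E_G\|S_{\rho_{r+1}}-S_{\rho_r}\|_{L^2}^2=\E_G\|S_{\rho_R}-S_{\rho_0}\|^2_{L^2}\le\frac14 .
\]
We fix $r<R$ for which the summand is at most $1/(4R)$. Let $\hat\rho$ and $\hat\rho'$ be the conditional laws of $X^I$ and $X^{I'}$ given $\hat O_r$. By \eqref{eq.swap}, both $(\hat\rho,\rho_r)$ and $(\hat\rho',\rho'_r)$ are distributed as $(\rho_{r+1},\rho_r)$. Lemma \ref{lem.quantile}\,a) and the Cauchy--Schwarz inequality give
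\begin{equation}\label{eq.close}
\E_G\int_0^1\|q^u(\hat\rho)-q^u(\rho_r)\|\,du=\E_G\int_0^1\|q^u(\hat\rho')-q^u(\rho'_r)\|\,du\le\frac1{2\sqrt R}.
\end{equation}

\smallskip\noindent\emph{Step 3: comparison of the costs.}
We display only the trajectory arguments of $c$ and $f$. The other arguments of $c(Y^I)$ are determined by $O_r$. So Lemma \ref{lem.quantile}\,b), applied conditionally on $O_r$, yields
\[
\E_G\int_0^1c\big(q^u(\rho_r)\big)\,du\le\E_G\,c(X^I).
\]
The subsidy is unchanged, because $\E_G\int_0^1\|q^u(\rho_r)\|\,du=\E_G\|S_{\rho_r}\|_{L^1}=\E_G\|X^I\|$.

The other arguments of $f^\circ(Y^I,Y^{I'})$ are determined by $\hat O_r$. Applying Lemma \ref{lem.quantile}\,b) to the conditional law of $(X^I,X^{I'})$ given $\hat O_r$, we get
\[
\E_G\int_0^1f^\circ\big(q^u(\hat\rho),q^u(\hat\rho')\big)\,du\le\E_G\,f^\circ(X^I,X^{I'}).
\]
By \eqref{eq.close} and Jensen's inequality for $\varpi$, replacing $(\hat\rho,\hat\rho')$ by $(\rho_r,\rho'_r)$ increases the left-hand side by at most $2\eps_R$. Altogether,
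\[
\int_0^1\J_G(\phi_r^u)\,du\le v_G(h)+\eps_R ,
\]
and we fix $u$ with $\J_G(\phi^u_r)\le v_G(h)+\eps_R$.

\smallskip\noindent\emph{Step 4: truncation.}
Call a pattern bad if $\bar c_{\phi^u_r}(\p)>2K+|h|$, and let $a$ be the probability of the bad patterns. Define $\phi$ by using $\bar X^\theta$ on bad patterns and $\phi^u_r$ on the others. The private cost decreases by at least $(K+|h|)a$. The subsidy term increases by at most $|h|a$, and the interaction term by at most $\frac12K\cdot2a$. Hence $\J_G(\phi)\le\J_G(\phi^u_r)$, which proves a).

\smallskip
b) For this rule, $\J_{G'}(\phi)$ is the integral with respect to $\Pi_R(G')$ of a function with oscillation at most $3K+2|h|$. Thus
\begin{equation}\label{eq.transfer}
\J_{G'}(\phi)\le v_G(h)+\eps_R+(3K+2|h|)\,d_{\rm TV}\big(\Pi_R(G),\Pi_R(G')\big).
\end{equation}
Now use $v_{G'}(h)\le\J_{G'}(\phi)$, and exchange the two networks.

c) This follows from a), Lemma \ref{lem.rule} with $\delta=\sqrt{\eps_R}$, and \eqref{eq.D}.
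\end{proof}

We turn to the convergence problem. A \emph{test function} is a bounded measurable function of an observation and of finitely many trajectories that is uniformly continuous in the trajectories, uniformly in the observation. It only has to be defined on trajectories of finite private cost.

\begin{theorem}\label{thm.conv}
Let $(G_n)$ converge locally to $(\Pi_r)_r$.
\begin{enumerate}
\item[a)] For every $h$, $v_{G_n}(h)\to v(h):=\inf_\phi\J_\infty(\phi)$, the infimum being over local rules. The function $v$ is concave, hence differentiable outside a countable set.
\end{enumerate}
Let $v$ be differentiable at $h$. Then the limit game has a strong equilibrium $(X_*,X'_*)$, depending only on $(\Pi_r)_r$ and $h$, such that the following hold for any optimal profiles $X^n$ on $G_n$.
\begin{enumerate}
\item[b)] For every $r$ and every test function $g$,
\[
\E_{G_n}\,g(\hat O_r,X^{n,I},X^{n,I'})\to\E_\infty\,g(\hat O_r,X_*,X'_*).
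\]
Moreover, if $(I_a)_{a\le2^r}$ is an $r$-sample from a uniform player, with observation $O_r$, then $\E_{G_n}\,g(O_r,(X^{n,I_a})_a)$ converges for every test function $g$, and the limit depends on the networks only through $(\Pi_r)_r$.
\item[c)] If $|V_n|\to\infty$, then for every test function $g$ on $\Omega^0\times\mathcal Y$,
\[
\E\Big|\frac1{|V_n|}\sum_{i\in V_n}g(Y^{n,i})-\E_\infty\big[g(Y_*)\,\big|\,\omega^0\big]\Big|\to0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
a) For every local rule, $v_{G_n}(h)\le\J_{G_n}(\phi)\to\J_\infty(\phi)$. Conversely, the argument for \eqref{eq.transfer} gives
\[
v(h)\le v_{G_n}(h)+\eps_R+(3K+2|h|)\,d_{\rm TV}\big(\Pi_R(G_n),\Pi_R\big).
\]
Let $n\to\infty$ and then $R\to\infty$.

b) Choose local rules $\phi_m$, of orders $r_m$, with $\J_\infty(\phi_m)\to v(h)$. This choice involves only $(\Pi_r)_r$ and $h$. By Lemma \ref{lem.rule} and a), for every $\delta>0$,
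\[
\limsup_n\E_{G_n}\|X^{n,I}-\phi_m(O)\|\le\frac{2v(h)-v(h+\delta)-v(h-\delta)}\delta+\frac{\J_\infty(\phi_m)-v(h)}\delta .
\]
Let $m\to\infty$ and then $\delta\to0$. Differentiability at $h$ yields
\begin{equation}\label{eq.approx}
\lim_m\limsup_n\E_{G_n}\|X^{n,I}-\phi_m(O)\|=0 ,
\end{equation}
and the same holds for $I'$ and $O'$. Since
\[
\E_\infty\|\phi_m(O)-\phi_l(O)\|=\lim_n\E_{G_n}\|\phi_m(O)-\phi_l(O)\|,
\]
the sequence $(\phi_m(O),\phi_m(O'))$ is Cauchy in $L^1$ on the limit space. Let $(X_*,X_*')$ be its limit.

For the first convergence, replace $(X^{n,I},X^{n,I'})$ by $(\phi_m(O),\phi_m(O'))$. The error is controlled by \eqref{eq.approx}, and we can let $n\to\infty$ and then $m\to\infty$. For the second, draw an independent $r_m$-sample from each $I_a$, and replace $X^{n,I_a}$ by the value of $\phi_m$ on it. Each $I_a$ is uniform, so \eqref{eq.approx} controls the error again. The new expectation is the integral of a fixed bounded function with respect to $\Pi_{r+r_m}(G_n)$, and therefore converges.

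It remains to prove \eqref{eq.nash}. For a fixed sample from $i$, the rule $\beta$ defines an adapted deviation of player $i$. Averaging the Nash inequalities gives
\[
\E_{G_n}\big[c_h(Y^{n,I})+f^\circ(Y^{n,I},Y^{n,I'})\big]\le\E_{G_n}\big[c_h(Y_\beta)+f^\circ(Y_\beta,Y^{n,I'})\big].
\]
The terms containing $f^\circ$ are expectations of test functions, so they converge. So does $\E_{G_n}c_h(Y_\beta)$, because $\bar c_\beta$ is bounded. Finally,
\begin{align*}
\lim_n\E_{G_n}c_h(Y^{n,I})&=v(h)-\tfrac12\E_\infty f^\circ(Y_*,Y'_*)\\
&=\lim_m\E_\infty c_h(Y_{\phi_m})\ge\E_\infty c_h(Y_*),
\end{align*}
by Fatou's lemma along an almost surely convergent subsequence.

c) By \eqref{eq.approx}, we may replace the empirical average by $g_{n,m}$, the average of $g(Y_{\phi_m})$ over the sample for fixed noises. Two independent $r_m$-samples from uniform players have a player in common with probability at most $4^{r_m}/|V_n|$. The observations of two fixed disjoint lists are independent given $\omega^0$. Hence
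\[
\operatorname{Var}(g_{n,m}\,|\,\omega^0)\le4^{r_m}\sup|g|^2/|V_n|\to0\qquad\text{as }n\to\infty .
\]
Moreover, $\E[g_{n,m}|\omega^0]\to\E_\infty[g(Y_{\phi_m})|\omega^0]$ uniformly in $\omega^0$, by convergence in total variation. We conclude by letting $m\to\infty$.
\end{proof}

\subsection{Remarks}

\begin{remark}[The selected equilibrium]\label{rem.meaning}
By \eqref{eq.approx}, two independent samples from the same player give asymptotically the same value of $\phi_m$. So $X_*$ does not depend on the randomness of the sampling. In Example \ref{ex.networks}\,a) it is a function of $(\omega^0,\omega^I)$ alone, and \eqref{eq.nash} says that it is a best response to its own conditional law given $\omega^0$. This is a strong MFG equilibrium. In Example \ref{ex.networks}\,b), $X_*$ is an adapted function of the limiting rooted graph, the noises at its vertices and the common noise.
\end{remark}

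\begin{remark}[Necessity of the hypotheses]\label{rem.sharp}
Take $\pi=\delta_0$ and no noise, so that $\X=[0,1]$, and let $c=\infty$ outside $\{0,1\}$.
\begin{enumerate}
\item \emph{Submodularity.} Let $c=0$ on $\{0,1\}$, $f=1-|x-x'|$ and $h=0$. Complete graphs and balanced complete bipartite graphs, with stochastic weights, have the same local limit. Their values tend to $1/4$ and $0$.
\item \emph{Symmetry.} On a path with weights $1/2$, let each player pay $\frac12|x-x'|$ for disagreeing with her predecessor only. The orientation can be encoded by types modulo $3$. Let the private cost on $\{0,1\}$ vanish, except for the first player, who pays $x$ in one sequence of games and $1-x$ in another. The local limits agree. Yet for all $|h|<1/2$ the unique Nash equilibrium is identically $0$ in the first sequence and identically $1$ in the second.
\item \emph{Exceptional subsidies.} Let $c=0$ on $\{0,1\}$ and $f=|x-x'|$, on complete graphs. Both constant profiles are Nash equilibria for $|h|<1$. The sign of $h$ selects one of them, and at $h=0$ both are optimal.
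\end{enumerate}
\end{remark}

\section{Submodular games with regular controls}\label{sec.regular}

\subsection{Formulation of the model}
Let $B$ and $W^i$, $i\in V$, be Brownian motions and let $\xi^i$ be identically distributed square integrable random variables, all independent. Fix $M,\sigma>0$ and $\sigma^0\ge0$. Player $i$ chooses a $[-M,M]$-valued process $\alpha^i$, progressively measurable for the augmented filtration of all the noises and initial states. Her state is
\[
Z^i_t=\xi^i+\int_0^t\alpha^i_s\,ds+\sigma W^i_t+\sigma^0B_t ,
\]
and she minimizes
\[
\E\Big[\int_0^T\Big(\tfrac12|\alpha^i_t|^2+C^i_1(Z_t)\Big)dt+C_2^i(Z_T)\Big],\qquad
C^i_k(z):=l_k(z_i)-hz_i+\sum_jP_{ij}F_k(z_i,z_j).
\]

\begin{assumption}\label{ass.diff}
For $k=1,2$, the functions $l_k$ and $F_k$ are nonnegative, bounded and $C^2$, with bounded first and second derivatives. Each $F_k$ is symmetric and satisfies $\partial_z\partial_{z'}F_k\le0$.
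\end{assumption}

\subsection{Uniqueness and convergence of equilibria}

\begin{theorem}\label{thm.diff}
Under Assumption \ref{ass.diff}, the game has exactly one open-loop Nash equilibrium on every network. It is an optimal profile, and Theorems \ref{thm.local} and \ref{thm.conv} apply to it after a linear rescaling of $h$, with $\eps_R=C/\sqrt R$ for a constant $C$ independent of the network.

In particular, let $(G_n)$ converge locally, with $|V_n|\to\infty$. For all but countably many $h$, the empirical measure of the equilibrium paths $(Z^i)_{i\in V_n}$ converges in probability, in $\mathcal P(C([0,T]))$. Its limit is the conditional law, given $B$, of the state in a strong equilibrium of the limit game.
\end{theorem}

\begin{proof}
Take $\pi:=(dt+\delta_T)/(T+1)$, $\omega^0=B$ and $\omega^i=(\xi^i,W^i)$. Call $x\in\X$ feasible if $x_t=\frac12+\frac1{2MT}\int_0^ta_s\,ds$ for some measurable $a$ with $|a|\le M$. Associate with any $x$ the path $z_t:=\xi+\sigma W_t+\sigma^0B_t+MT(2x_t-1)$. Set $c:=\infty$ if $x$ is not feasible, and otherwise
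\[
c:=\int_0^T\big(\tfrac12a_t^2+l_1(z_t)\big)dt+l_2(z_T).
\]
Set also $f:=\int_0^TF_1(z_t,z'_t)\,dt+F_2(z_T,z'_T)$.

Weak compactness of the controls in $L^2([0,T])$ shows that $c$ is lower semicontinuous. If $x$ and $\tilde x$ are feasible, the derivatives of $x\vee\tilde x$ and $x\wedge\tilde x$ are, at a.e.\ time, those of $x$ and $\tilde x$ in some order. So both are feasible, and $c(x\vee\tilde x)+c(x\wedge\tilde x)=c(x)+c(\tilde x)$. The control $a=0$ has bounded cost, and $f$ is bounded, symmetric, Lipschitz and submodular. The terms in $h$ equal $-2MT(T+1)h\|x\|$, up to an integrable quantity that does not depend on the controls. Thus the game is an instance of the abstract model, and by Lemma \ref{lem.opt} it has an optimal profile, which is a Nash equilibrium.

For uniqueness we use the standard first order argument, as in \cite{DJS}. The gradient of the cost of player $i$ with respect to $\alpha^i$ is $\alpha^i+Q^i$, where
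\[
Q^i_t=\E\Big[\partial_{z_i}C_2^i(Z_T)+\int_t^T\partial_{z_i}C^i_1(Z_s)\,ds\,\Big|\,\mathcal F_t\Big].
\]
At a Nash equilibrium, $\alpha^i$ is therefore the projection of $-Q^i$ onto $[-M,M]$. With forward variable $(Z,B)$, this is a Markovian forward-backward system with constant invertible diffusion matrix, whose drift, driver and terminal condition are bounded and Lipschitz. Such a system has a unique square integrable solution \cite[Theorem 2.6]{De}. Hence the equilibrium is unique.

Feasible trajectories are uniformly Lipschitz. So a bounded Lipschitz function of $z\in C([0,T])$ is a test function, and the last claim follows from Theorem \ref{thm.conv}\,c).
\end{proof}

\section{Submodular games with singular controls and optimal stopping}\label{sec.singular}

The next two models are network versions of problems of the kind studied in \cite{DFFN}. The noises may be degenerate. In both, Theorems \ref{thm.local} and \ref{thm.conv} apply to the equilibria that minimize the potential.

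\begin{example}[Singular controls with finite fuel]
Keep $\pi$, $l_k$ and $F_k$ as in Section \ref{sec.regular}. A player chooses a nondecreasing $[0,1]$-valued process $x$, with $x_{0-}=0$, and her state is $z=\xi+\sigma W+\sigma^0B+x$. For a price $\gamma\ge0$ of class $C^1$, replace the quadratic control cost by
\[
\int_{[0,T]}\gamma_t\,dx_t=\gamma_Tx_T-\int_0^T\gamma_t'x_t\,dt .
\]
The nondecreasing trajectories form a closed sublattice of $\X$. On it, the private cost is bounded and continuous, and it satisfies the submodular inequality with equality. So Assumptions \ref{ass.reg} and \ref{ass.sub} hold.
\end{example}

\begin{example}[Optimal stopping]
Take $\pi=dt/T$ and identify a time $\tau$ with $x=\one_{[0,\tau)}$. These trajectories form a closed chain, and $\|x-x'\|=|\tau-\tau'|/T$. Every function on a chain is submodular. Hence $c$ can be any bounded nonnegative measurable function of the noises and of $\tau$ that is lower semicontinuous in $\tau$. The interaction can be any nonnegative, continuous, symmetric and submodular function of $(\tau,\tau')$. An example is $T-\tau\wedge\tau'$, which rewards the time during which both neighbours are active.
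\end{example}

\section{Ferromagnetic spin systems}\label{sec.spin}

\subsection{Formulation of the model}
Let $\Theta$ and the spin set $\Sigma$ be finite. Let $p_\theta$ be positive probability vectors on $\Sigma$, and let $\psi\colon\Sigma^2\to(0,\infty)$ be symmetric. For a finite simple graph $G=(V,E)$ with types, the partition function is
\[
Z(G):=\sum_{\sigma\in\Sigma^V}\prod_{i\in V}p_{\theta_i}(\sigma_i)\prod_{ij\in E}\psi(\sigma_i,\sigma_j).
\]
We consider two classes of models.
\begin{enumerate}
\item \emph{Two-spin ferromagnets}: $\Sigma=\{0,1\}$ and $\psi(0,0)\psi(1,1)\ge\psi(0,1)^2$. The $p_\theta$ are arbitrary, so Ising models with fields of both signs are included.
\item \emph{Potts ferromagnets}: $\Sigma=\{1,\dots,q\}$ with $q\ge2$, $\psi(\sigma,\sigma')=1+w\one_{\{\sigma=\sigma'\}}$, and $p(\sigma)$ proportional to $\exp(\lambda\one_{\{\sigma=1\}})$, where $w,\lambda\ge0$.
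\end{enumerate}
For $m,m'\in\mathcal P(\Sigma)$, let
\[
b(m,m'):=\max_\rho\Big\{\int\log\psi\,d\rho-H(\rho\,|\,m\otimes m')\Big\},
\]
where $\rho$ ranges over the couplings of $m$ and $m'$. The function $b$ is continuous, with values between $\min\log\psi$ and $\max\log\psi$. The \emph{Bethe partition function} is defined by
\[
\log Z_{\rm B}(G):=\max_{(m_i)\in\mathcal P(\Sigma)^V}\Big\{-\sum_iH(m_i\,|\,p_{\theta_i})+\sum_{ij\in E}b(m_i,m_j)\Big\}.
\]
For a random rooted tree $(\mathsf T,o)$ with types and finite expected root degree, the \emph{Bethe free energy} is, in the variational form of \cite{DMS},
\begin{equation}\label{eq.bethe}
\B:=\sup_m\E\Big[-H(m_o\,|\,p_{\theta_o})+\frac12\sum_{j\sim o}b(m_o,m_j)\Big].
\end{equation}
Here $m_j=m(\mathsf T,j)$, and $m$ ranges over the measurable $\mathcal P(\Sigma)$-valued functions of a rooted tree with types.

\subsection{Reformulation and preliminary results}
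An \emph{$N$-lift} of $G$ has vertex set $V\times\{1,\dots,N\}$, with inherited types, and one perfect matching between the fibres of $i$ and $j$ for each $ij\in E$. Let $G^{(N)}$ be the lift with independent uniform matchings. We use Vontobel's theorem \cite{Vo}: for every finite spin set and every $G$,
\begin{equation}\label{eq.lift}
\limsup_{N\to\infty}\frac1N\log\E\,Z(G^{(N)})=\log Z_{\rm B}(G).
\end{equation}
Let $s_R(G)$ be the fraction of vertices whose ball of radius $R$ does not induce a tree. It does not increase under lifts or deletion of edges. Put $\kappa:=\max\log\psi-\min\log\psi$.

\begin{proposition}\label{prop.spin}
Consider a two-spin ferromagnet on graphs with degrees at most $\Delta$.
\begin{enumerate}
\item[a)] The free energy $|V|^{-1}\log Z$ converges along every Benjamini--Schramm convergent sequence.
\item[b)] For every $G$ and $R\ge1$,
\[
\frac1{|V|}\big|\log Z(G)-\log Z_{\rm B}(G)\big|\le\Delta\kappa\Big(\frac1{\sqrt R}+3s_R(G)\Big).
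\]
\end{enumerate}
\end{proposition}

\begin{proof}
We realize the free energy as a value. Take $T=2$ and $\pi=\frac12(\mathrm{Leb}_{[0,1]}+\delta_2)$, and give each edge the weight $1/\Delta$. There is no common noise, and the noise of a player is a Brownian motion $W$ on $[0,1]$. Choose $z_\theta$ with $\P(W_1>z_\theta)=p_\theta(1)$, and fix an increasing homeomorphism $\iota\colon\R\to(0,1)$. Call $x$ feasible if
\begin{itemize}
\item $x_t=\iota(a_t)$ on $[0,1]$ for some $a\in H^1([0,1])$ with $a_0=0$;
\item $x_2\in\{0,1\}$ and $(2x_2-1)(W_1+a_1-z_\theta)\ge0$.
\end{itemize}
Let $c:=\frac12\int_0^1\dot a_t^2\,dt$ if $x$ is feasible, and $c:=\infty$ otherwise. Extend $\log\psi$ to $[0,1]^2$ so that it is affine in each variable, and set
\[
f:=\Delta\big(\max\log\psi-\log\psi(x_2,x'_2)\big).
\]

Sets of paths $a$ with bounded energy are compact for uniform convergence, and the second condition is closed. So $c$ is lower semicontinuous. The pairs $(a_1,x_2)$ allowed by that condition form a chain. Hence the feasible trajectories form a sublattice, on which $c$ is submodular as in Section \ref{sec.regular}. The choice $a=0$ has zero cost. Thus Assumptions \ref{ass.reg} and \ref{ass.sub} hold with $K=\Delta\kappa$ and $\varpi(s)=2\Delta\kappa s$, the case $\kappa=0$ being trivial.

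The Bou\'e--Dupuis formula \cite{BD} states that, for a bounded measurable functional $\Phi$ of a multidimensional Brownian motion $W$,
\[
-\log\E e^{-\Phi(W)}=\inf_\alpha\E\Big[\frac12\int_0^1|\alpha_t|^2dt+\Phi\Big(W+\int_0^\cdot\alpha_s\,ds\Big)\Big],
\]
the infimum being over progressively measurable square integrable $\alpha$. We apply it to $\Phi=-\sum_{ij\in E}\log\psi(\sigma_i,\sigma_j)$, where $\sigma_i=\one_{\{W^i_1>z_{\theta_i}\}}$. Then $\E e^{-\Phi(W)}=Z(G)$. For such $\alpha$, the law of $W+\int\alpha$ is absolutely continuous with respect to Wiener measure. So ties in the second condition have probability zero, and profiles of finite potential correspond exactly to controls $\alpha$. We obtain
\[
v_G(0)=\frac{|E|}{|V|}\max\log\psi-\frac1{|V|}\log Z(G).
\]
Part a) now follows from Theorem \ref{thm.conv}\,a).

A sample in a lift $\tilde G$ projects to a sample in $G$. The two $R$-samples have the same pattern whenever the ball of radius $R$ around the starting point in $G$ is a tree. Hence $d_{\rm TV}(\Pi_R(G),\Pi_R(\tilde G))\le s_R(G)$. By Theorem \ref{thm.local}\,b), every $N$-lift satisfies
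\[
\Big|\frac1N\log Z(\tilde G)-\log Z(G)\Big|\le|V|\Delta\kappa\Big(\frac1{\sqrt R}+3s_R(G)\Big).
\]
Part b) follows from \eqref{eq.lift}.
\end{proof}

\subsection{The Bethe formula}

\begin{theorem}\label{thm.bethe}
Let $(G_n)$ converge in the sense of Benjamini and Schramm to a random rooted tree, and let the degree of a uniform vertex of $G_n$ be uniformly integrable. For every two-spin ferromagnet and every Potts ferromagnet,
\[
\lim_n\frac1{|V_n|}\log Z(G_n)=\lim_n\frac1{|V_n|}\log Z_{\rm B}(G_n)=\B .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: for every spin set, $\liminf_n|V_n|^{-1}\log Z_{\rm B}(G_n)\ge\B$.}
Given $m$ in \eqref{eq.bethe}, let $m^R$ be its conditional expectation given the ball of radius $R$ around the root. Then $m^R\to m$ almost surely at the root. By unimodularity of the limit, the same holds at its neighbours \cite[Lemma 2.3]{AL}. By dominated convergence, it suffices in \eqref{eq.bethe} to consider functions of a ball of finite radius. Such a function, extended arbitrarily to all balls, can be evaluated at the vertices of $G_n$. Local convergence and uniform integrability give the claim.

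\smallskip\noindent\emph{Step 2: two-spin ferromagnets.}
Let $G^\Delta_n$ and $\mathsf T^\Delta$ be obtained by deleting all edges at vertices of degree larger than $\Delta$. Deleting an edge changes $\log Z$ and $\log Z_{\rm B}$ by at most $\max|\log\psi|$. By uniform integrability, the change per vertex tends to zero as $\Delta\to\infty$, uniformly in $n$. The same holds for the expectation in \eqref{eq.bethe}, uniformly in $m$. Since $s_R(G_n)\to0$ for each $R$, Proposition \ref{prop.spin}\,b) gives
\[
\log Z(G_n)-\log Z_{\rm B}(G_n)=o(|V_n|).
\]
It remains to bound $Z_{\rm B}(G_n)$ from above.

Identify $m\in\mathcal P(\{0,1\})$ with $m(1)$. Up to functions of one variable, $-b$ is the Legendre transform of
\[
\Lambda(s,s'):=\log\sum_{\sigma,\sigma'}\psi(\sigma,\sigma')e^{s\sigma+s'\sigma'}.
\]
The Hessian of $\Lambda$ is a positive definite covariance matrix, whose off-diagonal entry is nonnegative by the ferromagnetic condition. Its inverse has a nonpositive off-diagonal entry. Hence $-b$ is submodular on $(0,1)^2$, and on $[0,1]^2$ by continuity.

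The maximization defining $Z_{\rm B}(G_n^\Delta)$ is therefore an instance of the abstract model, with $\pi=\delta_0$, no noise, $h=0$, $c=H(\cdot\,|\,p_\theta)$ and $f=\Delta(\max\log\psi-b)$. Fix $\eps>0$. By Theorem \ref{thm.conv}\,a), there is a local rule $\phi$ with
\[
\lim_n\frac{\log Z_{\rm B}(G^\Delta_n)}{|V_n|}-\eps\le\E\Big[-\int H(\cdot\,|\,p_{\theta_o})\,d\rho_o+\frac12\sum_{j\sim o\text{ in }\mathsf T^\Delta}\int b\,d(\rho_o\otimes\rho_j)\Big].
\]
Here $\rho_j$ is the law, given $\mathsf T$, of the value of $\phi$ on a sample from $j$ in $\mathsf T^\Delta$. It is a function of $(\mathsf T,j)$. By Lemma \ref{lem.quantile}\,b), there is $u$ for which the right-hand side does not decrease when each $\rho_j$ is replaced by the point mass at $m_j:=q^u(\rho_j)$. This $m$ is admissible in \eqref{eq.bethe}. Letting $\eps\to0$ and $\Delta\to\infty$, we get $\limsup_n|V_n|^{-1}\log Z_{\rm B}(G_n)\le\B$.

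\smallskip\noindent\emph{Step 3: Potts ferromagnets.}
We use the rank two approximation of Bencs, Borb\'enyi and Csikv\'ari \cite{BBC}. Hats refer to the two-spin ferromagnet with $\hat p(1)=p(1)$ and
\[
\hat\psi(1,1)=1+w,\qquad\hat\psi(0,1)=1,\qquad\hat\psi(0,0)=1+\frac w{q-1}.
\]
Expanding the products over the edges gives
\begin{align*}
(e^\lambda+q-1)^{|V|}Z(G)&=\sum_{A\subset E}w^{|A|}\prod_C\big(e^{\lambda|C|}+q-1\big),\\
(e^\lambda+q-1)^{|V|}\hat Z(G)&=\sum_{A\subset E}w^{|A|}\prod_C\big(e^{\lambda|C|}+(q-1)^{|C|-e(C)}\big),
\end{align*}
where $C$ runs over the components of $(V,A)$, with $|C|$ vertices and $e(C)$ edges. The two factors agree if $C$ is a tree. Otherwise their ratio lies in $[1,q]$. A component with a cycle either has more than $R$ vertices or consists of vertices counted by $s_R(G)$. Therefore
\[
0\le\log Z(G)-\log\hat Z(G)\le|V|\big(R^{-1}+s_R(G)\big)\log q .
\]
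Applying this to the lifts of $G$ and using \eqref{eq.lift}, we get the same bounds for $\log Z_{\rm B}-\log\hat Z_{\rm B}$. By Step 2, both limits in the statement exist and equal $\hat\B$. By Step 1, $\hat\B\ge\B$.

For the converse, put $\hat\sigma:=\one_{\{\sigma=1\}}$, $k(1):=1$, and $k(\sigma):=1/(q-1)$ for $\sigma\ne1$. Given $\hat m\in\mathcal P(\{0,1\})$, let $m(\sigma):=\hat m(\hat\sigma)k(\sigma)$. Then $H(m\,|\,p)=H(\hat m\,|\,\hat p)$. If $\hat\rho$ is a coupling of $\hat m$ and $\hat m'$, then
\[
\rho(\sigma,\sigma'):=\hat\rho(\hat\sigma,\hat\sigma')\,k(\sigma)k(\sigma')\,\frac{\psi(\sigma,\sigma')}{\hat\psi(\hat\sigma,\hat\sigma')}
\]
is a coupling of $m$ and $m'$ that projects to $\hat\rho$. On its support, $\psi\,(m\otimes m')/\rho=\hat\psi\,(\hat m\otimes\hat m')/\hat\rho$. Hence $b(m,m')\ge\hat b(\hat m,\hat m')$, and so $\B\ge\hat\B$.
\end{proof}

\begin{example}[Erd\H{o}s--R\'enyi graphs]
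The random graph on $n$ vertices with edge probability $d/n$ converges locally in probability to the Galton--Watson tree with Poisson$(d)$ offspring, and its average degree converges to $d$. Passing to almost surely convergent subsequences, Theorem \ref{thm.bethe} shows that the Potts free energy converges in probability to $\B$, for all integers $q\ge2$ and all $d,w,\lambda\ge0$.
\end{example}

\end{document}
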